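\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Er}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\Exc}{\mathrm{Exc}}

\title[The sharp weighted $L^2$ inequality for the wave equation]{The sharp weighted $L^2$ inequality for the wave equation in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The optimal decay rate of conical averages of Fourier transforms of $\alpha$-dimensional measures in $\R^{n+1}$ is determined for all $n\ge4$ and all $\alpha$. Equivalently, the sharp Sobolev exponent is found for the wave maximal function over fractal measures. It follows that the conjecture of Barcel\'o, Bennett, Carbery, and Rogers on divergence sets for the wave equation is true in $\R^{4+1}$ and $\R^{5+1}$.
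\end{abstract}
\maketitle

\section{Introduction}

Let
\[ e^{it\sqrt{-\Delta}}g(x)=\int_{\R^n}e^{2\pi i(\langle x,\xi\rangle+t|\xi|)}\widehat g(\xi)\,d\xi. \]
Let $\mathcal D_n(s)$ be the supremum, over $g\in H^s(\R^n)$, of the Hausdorff dimension of the set where this function does not tend to $g(x)$ as $t\to0$. A conjecture of Barcel\'o, Bennett, Carbery, and Rogers \cite{BBCR}, recorded in \cite{HKL}, predicts that for $n\ge3$,
\begin{equation}\label{conj}
\mathcal D_n(s)=\begin{cases}n+2-4s&1/2<s\le1\\ n-2s&1<s\le n/2.\end{cases}
\end{equation}
The lower bound is known. Ham, Ko, and Lee \cite{HKL} proved \eqref{conj} for $n=3$, and for $s\ge(n+1)/4$ in higher dimensions. Du, Harris, and Li \cite{DHL} recently proved it for $n=4$ and $s\le11/20$.

These results come from a problem in Fourier decay. Let $\beta(\alpha,\Gamma^n)$ be the supremum of those $\beta$ for which
\[ \int_{1/2\le|\xi|\le1}|\widehat\mu(R\xi,R|\xi|)|^2\,d\xi\lesssim R^{-\beta}\mu(\R^{n+1})\sup_{x,r}r^{-\alpha}\mu(B(x,r)) \]
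for all $R\ge1$ and all measures $\mu$ on the unit ball of $\R^{n+1}$. Its value is known for $n=2$ \cite{Erdogan} and $n=3$ \cite{CHL}. For $n\ge4$ it was known for $\alpha\le(n-1)/2$, for $\alpha\ge n$, and for $n=4$ with $\alpha\ge19/5$; see \cite{DHL}, and \cite{Wang} for related $L^p$ inequalities. Put $j=\max\{4,\lfloor\alpha\rfloor+1\}$ and
\begin{equation}\label{sigma}
\sigma_n(\alpha)=\max\left\{0,\ \frac{\alpha+2-n}2,\ \frac{2\alpha-n-1}{j},\ 1-\frac{n+1-\alpha}{j-1}\right\}.
\end{equation}

\begin{theorem}\label{decay}
If $n\ge4$ and $0<\alpha<n$, then $\beta(\alpha,\Gamma^n)=\alpha-\sigma_n(\alpha)$.
\end{theorem}

\begin{theorem}\label{div}
If $n\ge4$ and $0<\alpha<n$, then
\[ \mathcal D_n\left(\frac{n-\alpha+\sigma_n(\alpha)}2\right)\le\alpha. \]
In particular, \eqref{conj} holds for every $s$ when $n=4$ or $n=5$. When $n\ge6$ it holds for $\frac12<s\le\frac12+\frac1{2(n-3)}$ and for $s\ge\frac{n-1}4$.
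\end{theorem}

By \cite[Theorem~3.1]{Harris}, the exponent in Theorem~\ref{div} is the sharp one for the corresponding maximal inequality, for all $n$ and $\alpha$. For $n\ge6$ and the remaining $s$, divergence sets of the matching dimension are not constructed here.

\subsection{Comments on the proof}
Decoupling is used, in a way descended from \cite{DZ,GIOW}, to replace the wave by a random pair consisting of a point of the fractal and a light ray through it. The main data are sets of \emph{scales}. The set $Z_l$ records the angular scales at which the rays through a point spread into $l$ dimensions, and $S$ records the scales at which the fractal branches along a ray. It must be shown that the plank around the ray holds only a small part of the fractal. This is done by enlarging the plank to a ball and following the growth of entropy.

The local input is Hochman's inverse theorem \cite{Hochman}. Branching at a scale in $S$, combined with spreading at a scale in $Z_l$, forces $l$ full dimensions transverse to the ray at the sum of the two scales. The curvature of the cone gives one more dimension, in the thin direction of the plank. This resembles the commutator argument of Einsiedler and Katok \cite{EK}. Inverse theorems play a related role in work on Furstenberg sets \cite{OS,CSWZ}. The local gains are added by taking conditionally independent copies, as in the proofs of non-Shannon inequalities \cite{ZY}. The size of the sumset of scales is controlled by a variant of an inequality of Mann \cite{Mann}.

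The gain in the thin direction can fail, as it does for the Knapp example. Failure at one thickness restricts the configuration at all angular scales, and Section~\ref{final} uses these restrictions to restart the argument from the thicker plank.

\section{Reduction to a weighted $L^2$ inequality}

Let $Ef(x,t)=\int e^{2\pi i(\langle x,\xi\rangle+t|\xi|)}f(\xi)\,d\xi$.

\begin{theorem}\label{main}
Let $n\ge4$, $0<\alpha<n$ and $R,\gamma\ge1$. Let $X$ be a disjoint union of unit balls in $B_{n+1}(0,R)$, at most $\gamma r^\alpha$ of which meet any ball of radius $r\ge1$. If $f$ is supported in $\{1/2\le|\xi|\le1\}$, then for every $\epsilon>0$,
\[ \int_X|Ef|^2\le C_\epsilon\,\gamma R^{\sigma_n(\alpha)+\epsilon}\|f\|_2^2. \]
\end{theorem}

\begin{proof}[Proof that Theorem~\ref{main} implies Theorems~\ref{decay} and \ref{div}]
By the reductions in \cite[Section~2]{DHL}, an inequality of this form with exponent $\sigma$ gives $\beta(\alpha,\Gamma^n)\ge\alpha-\sigma$ and $\mathcal D_n((n-\alpha+\sigma)/2)\le\alpha$. The $\epsilon$ can be removed because $n-\alpha+\sigma_n(\alpha)$ is continuous and strictly decreasing.

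The examples in \cite{CHL} show that $\alpha-\beta(\alpha,\Gamma^n)$ is at least the first two terms of \eqref{sigma}. The last two terms can exceed these only if $\alpha>\max\{3,(n+1)/2\}$, and then they are supplied by \cite[Proposition~2.4]{DHL}.

Finally, \eqref{conj} follows wherever one of the first two terms is the largest. This is so for all $\alpha$ if $n\le5$. For $n\ge6$ it is so when $\alpha\le(n+1)/2$ or $\alpha\ge n-2/(n-3)$.
\end{proof}

From now on fix $\sigma\in(\sigma_n(\alpha),1)$, and put
\[ d=n-1,\qquad \kappa=j-2,\qquad \nu=2\alpha-n-1-2\sigma,\qquad\omega=d-\alpha+2\sigma. \]
Then $2\le\kappa\le d-1$, and \eqref{sigma} gives
\begin{equation}\label{num}
\nu\le\kappa\sigma,\qquad\omega\ge\max\{1,(\kappa-1)(1-\sigma)\},\qquad2\omega+\nu=d-2+2\sigma.
\end{equation}
After a finite partition and a linear change of variables, $Ef$ becomes
\[ F(p)=\int_{\xi\sim1}\int_{[0,1)^d}e^{2\pi i\xi(p_3-\theta\cdot p_2+|\theta|^2p_1/2)}f(\theta,\xi)\,d\theta\,d\xi, \]
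where $p\in\R\times\R^d\times\R$. Identify $X$ with a set of lattice points, normalise $\|f\|_2=1$, and assume that $A=\int_X|F|^2\ge1$. Write $R=2^N$, and take logarithms to base 2. It suffices to show that for each small $\eta>0$ and all large $N$,
\begin{equation}\label{goal}
\log A\le\sigma N+\log\gamma+O(\eta N).
\end{equation}

\section{Preliminaries}

\subsection{Parameters}\label{par}
Take $\eta$ to be a power of $1/2$, and let $I=\eta^{-1}+2$. Given $\lambda_0$, put $\lambda_{i+1}=\eta^{20}\lambda_i^2/N$ and $\lambda_*=\lambda_{I+1}$. The number $\lambda_0$ will be chosen from a list of length $d\eta^{-12}+1$. The list starts at $\eta N$, and each later entry is the $\lambda_*$ of the one before. Let $\mathcal R$ consist of all the resulting $\lambda_i$ with $i\ge1$, and a much smaller number $\rho_*$. The remaining parameters are chosen in the order
\[ \rho_*/N\gg\epsilon\gg\delta\gg1/K\gg1/\ell_0\gg1/h\gg1/\ell\gg1/N. \]
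The ratio $\rho_*/N$ and the numbers $\epsilon,\delta,K,\ell_0,h,\ell$ are bounded above and below independently of $N$. Divisibility is assumed where convenient, and endpoints of intervals are ignored. Put $c=100$.

The symbol $\Er$ denotes an error of size at most $\tau N$, where $\tau$ can be made as small as desired, in terms of $\eta$, by the choice of $\rho_*/N$ and the later parameters. The words ``most'' and ``with high probability'' allow an exceptional proportion much smaller than $\delta$, in fact smaller than any prescribed function of $\delta$.

\subsection{Cells and entropy}
Put
\[ p^\theta=(p_1,\ p_2-p_1\theta,\ p_3-\theta\cdot p_2+\tfrac12|\theta|^2p_1), \]
so that $(p^\theta)^{\theta'}=p^{\theta+\theta'}$. Its coordinates are called long, medium and short. Let $\theta_z$ be $\theta$ rounded down to a multiple of $2^{-z}$.

For a random pair $(p,\theta)$ and $z\ge\max\{x-y,y-u\}$, the \emph{cell} $[x,y,u]_z$ is the random variable consisting of $\theta_z$ and the dyadic box containing $p^{\theta_z}$ with long, medium and short sides $2^x,2^y,2^u$. If $z'>z$, then $[x,y,u]_{z'}$ and $([x,y,u]_z,\theta_{z'})$ determine each other up to $O(1)$ possibilities. Without a subscript, $\theta$ itself is used. Write
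\[ C(x,z)=[x,x-z,x-2z]_z, \]
and say that $(x,z)$ has \emph{width} $x-z$ and lies on the \emph{line} $u=x-2z$.

The information of $U$ given $V$ is the random variable $-\log\mathbb P(U\mid V)$, whose mean is $H(U\mid V)$. Two standard facts will be used.
\begin{enumerate}
\item[(E1)] Further conditioning increases information by more than $t$ with probability at most $2^{-t}$.
\item[(E2)] Suppose a sequence of random variables is conditioned on an event of probability $2^{-a}$, or on a variable having mutual information $a$ with the sequence. Then the mean relative entropies between the new and old laws of each term, given its predecessors, sum to at most $a$.
\end{enumerate}

For a random vector $U$, let $\langle U\rangle_i$ be the dyadic cube of side $2^{-i}$ containing it. The level $i$ \emph{component} of $U$ is its law given $\langle U\rangle_i$, rescaled to the unit cube. A probability measure is \emph{$(l,K)$-spread} if it gives mass at most $1-1/K$ to the $1/K$-neighbourhood of every affine $(l-1)$-plane. A mixture of measures, at least half of which are $(l,K)$-spread, is $(l,2K)$-spread.

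Given a cell $C=C(x,z)$ and a depth $H$, rescale $C$ to the unit cube. Let $Q$ and $\Theta$ be the rescaled versions of $p^{\theta_z}$ and $\theta-\theta_z$, and let $P=(P_1,P_2,P_3)=Q^\Theta$, all rounded to multiples of $2^{-H}$. Define the \emph{defect}
\[ D_H(x,z)=I(Q;\Theta\mid C)+I(P_1;P_2\mid C,\Theta)+I(P_3;P_1,P_2\mid C,\Theta). \]

\begin{lemma}\label{defect}
The sum of $D_H$ over the points of any translate of $H\mathbb Z^2$ in a square of side $\Lambda\ge H$ is $O(\Lambda+\Lambda^2/H^2)$.
\end{lemma}
\begin{proof}
The first term is the drop in the entropy of $\theta_{z+H}$ when the conditioning passes from $C(x,z)$ to $C(x-H,z)$. It telescopes in $x$. The second is at most $O(1)$ plus the drop in the entropy of $P_1$ on passing from $C(x,z)$ to $C(x,z+H)$. This telescopes in $z$.

For the third, let $e(x,z)=H(P_3\mid C,\Theta)$. Conditioning on $P_1,P_2$ is no stronger, up to $O(1)$, than conditioning on $C(x-2H,z-H)$ and $\theta_{z+H}$. So the third term is at most $e(x,z)-e(x-2H,z-H)+O(1)$, plus the first term of $D_{2H}(x-2H,z-H)$. These also telescope. Every boundary term is $O(H)$.
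\end{proof}

\subsection{The inverse theorem}
Hochman's theorem \cite[Theorem~2.8]{Hochman} includes the following statement. Given $\tau>0$ and $M$, there is $\tau_1>0$ such that, for large $m$, the following holds. Let $U,V$ be independent random vectors in the unit cube with $H(\langle U+V\rangle_m)\le H(\langle U\rangle_m)+\tau_1m$. Then there are subspaces $W_i$ such that, with probability at least $1-\tau$ over $U$, $V$ and $0\le i\le m$:
\begin{itemize}
\item the level $i$ component of $U$ has entropy at least $(\dim W_i-\tau)M$ at scale $2^{-M}$;
\item that of $V$ has mass at least $1-\tau$ within distance $\tau$ of a translate of $W_i$.
\end{itemize}

\begin{lemma}\label{inverse}
Given $K',M,\tau$, there is $\tau'>0$ such that the following holds for large $h$. Let $U,V$ be bounded random vectors with
\[ I(\langle U\rangle_h;\langle V\rangle_h)\le\tau'h,\qquad H(\langle U+V\rangle_h)\le H(\langle U\rangle_h)+\tau'h. \]
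Choose $0\le i\le h$ uniformly. With probability at least $1-\tau$, if the level $i$ component of $V$ is $(l,K')$-spread, then that of $U$ has entropy at least $(l-\tau)M$ at scale $2^{-M}$.
\end{lemma}
\begin{proof}
Fix a large $m$. Compare the law of $(\langle U\rangle_{i+m},\langle V\rangle_{i+m})$ given $(\langle U\rangle_i,\langle V\rangle_i)$ with the product of the components. The mean relative entropy is
\[ I(\langle U\rangle_{i+m};\langle V\rangle_{i+m})-I(\langle U\rangle_i;\langle V\rangle_i), \]
and the sum of this over $i\le h-m$ is at most $m\tau'h$. So if $\tau'$ is small, the two laws are close in total variation outside a set of small probability. Also,
\begin{align*}
H(\langle U+V\rangle_h)&\ge\frac1m\sum_iH(\langle U+V\rangle_{i+m}\mid\langle U\rangle_i,\langle V\rangle_i)-O(h/m+m),\\
H(\langle U\rangle_h)&=\frac1m\sum_iH(\langle U\rangle_{i+m}\mid\langle U\rangle_i)+O(m).
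\end{align*}
Convolution lowers entropy by at most $O(1)$. Hence, outside a set of small probability, the pair of components satisfies the hypothesis of Hochman's theorem. Apply that theorem with a tolerance much smaller than $\tau$ and $1/K'$. A spread component forces $\dim W_i\ge l$, and closeness in total variation transfers the conclusion to the joint law.
\end{proof}

By Markov's inequality, the lemma also holds when everything is conditioned on a further random variable.

\subsection{A sumset inequality}
When $z_0=-\infty$, the next lemma is a continuous form of the inequality in \cite{Mann}.

\begin{lemma}\label{mann}
Let $S$ and $Z$ be finite unions of closed intervals, $Z$ having $J$ components. Suppose that $a>0$ and $|S\cap[0,s]|\ge as$ for all $s\ge0$. Let $e\ge0$, let $T\subseteq[z,\infty)$ be bounded, and put $t^*=\sup T$. Suppose that for each $t\in T$ there is $z_0=z_0(t)$ such that $Z\cap[z,t]$ has a point exceeding $z_0+e$, and
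\begin{equation}\label{bent}
\max\{t-z',\,t+z_0-2z'\}\notin S\quad\text{for all }z'\in Z\cap[z,t]\text{ with }|z'-z_0|>e.
\end{equation}
Then $|T|+|Z\cap[z,t^*]|\le(1-a)(t^*-z)+2eJ$.
\end{lemma}
\begin{proof}
Since $0\in S$, the set $T$ misses $Z$. Split $T$ into groups $T_1<T_2<\cdots$ according to the component of $\R\setminus Z$. Let $t_i=\sup T_i$ and $t_0=z$; by a limiting argument, assume $t_i\in T_i$. Let $b$ be the last point of $Z$ before $T_i$, and put $n(s)=|[0,s]\setminus S|$.

By \eqref{bent}, $T_i-b\subseteq[0,t_i-b]\setminus S$. The map in \eqref{bent} with $t=t_i$ sends $Z\cap[t_{i-1},b]$, apart from a set of length $2e$, into $[t_i-b,\infty)\setminus S$. Put $s_0=t_i-z_0(t_i)$ and $w=z_0(t_i)-t_{i-1}$. Then $|T_i|+|Z\cap[t_{i-1},t_i]|-2e$ is at most $n(t_i-t_{i-1})$ if $w\le0$, and at most
\[ n(s_0)+\tfrac12\big(n(s_0+2w)-n(s_0)\big) \]
if $w>0$. Both bounds are at most $(1-a)(t_i-t_{i-1})$. Sum over $i$.
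\end{proof}

The density hypothesis is only needed on the range of values occurring in \eqref{bent}, since a half-line can be added to $S$.

\section{From the wave to a random light ray}

The cone decoupling theorem of Bourgain and Demeter \cite{BD} will be used in the following form. Suppose that the Fourier support of a function lies within $O(L^{-2})$ of the cone, over $L^{-1}$-caps lying within $O(L^{-1})$ of an affine $k$-plane in the variable $\theta$. For $q=2(l+2)/l$, the $\ell^2L^q$ decoupling constant into these caps is at most $C_\tau L^{\tau+(k-l)_+/(l+2)}$ for every $\tau>0$. This follows by projecting onto the cone in $\R^{k+2}$. For $l=0$ it is the Cauchy--Schwarz inequality.

Put $z_j=j\epsilon N$ and $u_*=3\epsilon N$.

\begin{proposition}\label{wave}
There are a scale $\bar z=z_{\bar\jmath}\le N/2$, a random pair $(p,\theta)$ with $p\in X$, nested sets $Z^0_d\subseteq\dots\subseteq Z_1^0\subseteq[0,\bar z]$, and measures $G_1,\dots,G_d$ on $[0,\bar z]$ with sum $G$, such that the following hold.
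\begin{enumerate}
\item[(a)] If $z\in Z_l^0$, then with high probability the level $z$ component of $\theta$ given $p$ is $(l,K_*)$-spread, where $K_*$ is independent of $N$.
\item[(b)] $G_l(J)\le|Z_l^0\cap J|+\Er$ for intervals $J$, and $G_l([z,\bar z])\le(1-\sigma)(\bar z-z)+\Er$.
\item[(c)] For $j\le\bar\jmath$,
\[ \sum_{j\le i<\bar\jmath}H\big([2z_i,z_i+u_*,u_*]_{z_i}\,\big|\,[2z_{i+1},z_i+u_*,u_*]_{z_i}\big)\ge2\sigma(\bar z-z_j)-\Er. \]
\item[(d)] $H(p\mid[u_*+2\bar z,u_*+\bar z,u_*])+G([0,\bar z])-(d+2\sigma)\bar z\ge\log A-\sigma N-\Er$.
\end{enumerate}
Parts (c) and (d) persist after conditioning on an event of probability at least $2^{-\epsilon^3N}$.
\end{proposition}

\begin{proof}
A plank $T$ of level $z$ consists of a dyadic cap $\tau$ of side $2^{-z}$, and a dyadic box with sides $2^{2z},2^z,1$ in the coordinates $p^\theta$, where $\theta$ is the corner of $\tau$. Let $F_\tau$ be the part of $F$ over $\tau$. For each $\tau$ let $\{\chi_T\}$ be a Schwartz partition of unity with Fourier support in a small multiple of the dual box. As usual, rapidly decaying tails are discarded, boxes are identified with their $R^{o(1)}$-dilates, and $\lessapprox$ hides factors $R^{o(1)}$.

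Families $\mathbb T_j$ of planks of level $z_j$ will be constructed so that $|F_\tau|^2\gtrsim a_j$ somewhere on each $T\in\mathbb T_j$. Pigeonholing gives $\mathbb T_0\subseteq X$ with $|\mathbb T_0|a_0\gtrapprox A$.

\emph{Trees.} Choose constants $K_0\ll K_1\ll\cdots$. At step $j$, the children of a cap are its subcubes of relative side $1/K_j$. A set of children is \emph{$k$-flat} if, after rescaling, they all meet the $1/K_j$-neighbourhood of one affine $k$-plane. It is \emph{$k$-good} if also its size is a power of 2 and no $(k-1)$-flat subset contains more than half of it.

By repeated halving, every set of children has a good subset of proportion at least $2^{-d-1}$. It therefore splits into $O(\log K_j)$ good sets. Working upwards from the leaves, any set of caps of level $z_{j+1}$ inside a cap of level $z_j$ splits into $2^{\epsilon_jN}$ trees. In each tree, the vertices of a given generation all have $k$-good sets of children, with the same $k$ and the same size. Here $\epsilon_j\to0$ as $K_j\to\infty$, so it may be assumed that $\epsilon_0\ll\epsilon^4$ and $\epsilon_{j+1}\log K_j\ll\epsilon$.

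\emph{One step.} Put $\Delta=2^{\epsilon N}$. For each cap $\tau$, rescale so that its planks are unit cubes, and group them into cubes $B$ of side $\Delta^2$. On $B$, expand $F_\tau=\sum\chi_{T'}F_{\tau'}$ over planks of level $z_{j+1}$. Sort these planks by the dyadic size of $\|\chi_{T'}F_{\tau'}\|_\infty^2$, then by the dyadic number of planks per cap in the class, and then into trees of caps.

By pigeonholing, a fraction $2^{-O(\epsilon_jN)}$ of $\mathbb T_j$ can be retained so that each occupied $B$ has the following properties.
\begin{itemize}
\item It contains $\sim n_j$ retained planks.
\item It carries one class of new planks, with $M_j$ caps, $\sim n_j'$ planks per cap, and $\|\chi_{T'}F_{\tau'}\|_\infty^2\sim a_{j+1}$.
\item The sum $F_B$ over this class satisfies $|F_B|^2\ge2^{-O(\epsilon_jN)}a_j$ somewhere on each retained plank.
\end{itemize}
These parameters, and the sequence of values of $k$ in the tree, do not depend on $B$. Let $\mathbb T_{j+1}$ be the union of the chosen classes, counted with multiplicity; each plank occurs $\lessapprox1$ times. Let $\zeta_{j,l}$ be the proportion of generations with $k\ge l$. Define $g_j$ and $\phi_j$ by
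\[ \Delta^{g_j}=\frac{a_j}{M_ja_{j+1}},\qquad\Delta^{2\phi_j}=\frac{n_ja_j}{M_jn_j'a_{j+1}\Delta^d}. \]

On each hyperplane $p_1=\mathrm{const}$, orthogonality gives $\int|F_B|^2\lessapprox M_jn_j'a_{j+1}\Delta^d$. By local constancy,
\begin{equation}\label{slab}
\text{each long position holds a fraction }\le\Delta^{-2\phi_j+\epsilon}\text{ of the retained planks in }B.
\end{equation}
In particular $\phi_j\le1+\epsilon$.

Next, iterate decoupling down the tree with $q=2(l+2)/l$. Up to factors $\Delta^{\epsilon}$, the norm $\|F_B\|_q$ is at least $n_j^{1/q}a_j^{1/2}$, and the part over one cap has norm at most $(n_j'\Delta^{d+2})^{1/q}a_{j+1}^{1/2}$. Hence
\[ g_j\le\frac2{l+2}\sum_{l'>l}\zeta_{j,l'}+\frac l{l+2}(g_j+2-2\phi_j)+O(\epsilon). \]
That is, $g_j\le l(1-\phi_j)+\sum_{l'>l}\zeta_{j,l'}+O(\epsilon)$ for $0\le l\le d$. Let $\psi_j$ be the point of $[0,1]$ nearest to $1-\phi_j$. Minimising over $l$ gives
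\begin{equation}\label{gain}
g_j\le\sum_{l=1}^d\min\{\zeta_{j,l},\psi_j\}+O(\epsilon).
\end{equation}

\emph{Choice of $\bar z$.} Up to factors $2^{\epsilon N}$, $|\mathbb T_j|=|\mathbb T_0|\prod_{i<j}M_in_i'/n_i$. When $z_j=N/2$, Plancherel's theorem gives $|\mathbb T_j|a_jR^{d/2}\lessapprox1$. So $\Phi_j=2\epsilon N\sum_{i<j}\phi_i$ ends with a value at least $\log A-\Er$. Choose $\bar\jmath$ to maximise $\Phi_j-2\sigma z_j$. Then
\begin{equation}\label{suffix}
\Phi_{\bar\jmath}-2\sigma\bar z\ge\log A-\sigma N-\Er,\qquad\Phi_{\bar\jmath}-\Phi_j\ge2\sigma(\bar z-z_j).
\end{equation}
Give $G_l$ the density $\min\{\zeta_{j,l},\psi_j\}$ on $[z_j,z_{j+1}]$. The second part of (b) follows.

\emph{The random pair.} Choose $p=T_0$ uniformly from $\mathbb T_0$. Given $T_j$, condition on its being retained, let $B_j$ be its cube, and choose a cap uniformly from the tree of $B_j$. Then choose $T_{j+1}$ uniformly among the planks of the class with that cap. Each $T_{j+1}$ is uniform on $\mathbb T_{j+1}$ up to a constant factor. Let $\theta$ be the corner of the cap of $T_{\bar\jmath}$. The point $p$ stays in an $R^{o(1)}$-dilate of each $B_j$, and its long coordinate is that of $T_j$.

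Given the past, each generation of the cap chosen at step $j$ is uniform on a good set. The later conditionings have probability $2^{-O(\epsilon_{j+1}N)}$. By (E2), most generations remain spread with high probability. A coarser component is a mixture of finer ones. So (a) and the first part of (b) hold if $Z_l^0$ consists of the $\log K_j$ scales preceding each such generation with $k\ge l$.

Part (c) follows from \eqref{slab} and \eqref{suffix}. For (d), each value of $(p,\theta)$ has probability at most $2^{\Er}(|\mathbb T_0|\prod_{j<\bar\jmath}M_j)^{-1}$, while the cell in (d) takes $O(|\mathbb T_{\bar\jmath}|)$ values. The entropy in (d) is therefore at least
\[ \sum_{j<\bar\jmath}\log(n_j/n_j')-\Er=\Phi_{\bar\jmath}+d\bar z-\epsilon N\sum_{j<\bar\jmath}g_j-\Er. \]
Now use \eqref{gain} and \eqref{suffix}. Both (c) and (d) came from pointwise upper bounds for probabilities, which gives the last assertion.
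\end{proof}

\section{Saturation}

\subsection{Uniformisation}
Let $N_l(L)$ be the set of $z$ such that $[z,z+L]$ meets $Z_l^0$. At such $z$ the component of $\theta$ given $p$ is $(l,2^{L+2}K_*)$-spread with high probability. Take $K=2^{L+4}K_*$, and choose $\ell_0,h,\ell$ accordingly. By pigeonholing along a rapidly increasing sequence, $L$ can be chosen so that for some $L'\gg\ell$, each $|N_l(2L')|-|N_l(L)|$ is a very small multiple of $N$. Let $Z_l$ be the union of the grid intervals of length $L'$ that meet $Z_l^0$. Spreading then holds at most scales of $Z_l$, apart from a negligible set of these intervals.

For $\rho\in\mathcal R$ and $(u_0,z_0)\in\rho\mathbb Z^2$ of size $O(N)$, form a \emph{tile}: the cell
\[ C_*=C(u_0+2z_0+50\rho,\ z_0-25\rho), \]
with its variables $\Theta,P_1,P_2,P_3$ at depth $200\rho$. Every cell $C(u+2z,z)$ with $|u-u_0|,|z-z_0|\le10\rho$ lies between $C_*$ and this refinement. Cut the binary digits into blocks of length $\ell_0$.
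\begin{itemize}
\item For $x\in u_0+2[z_0,z_0+\rho)$, let $\mathsf m(x)$ be $\ell_0^{-1}$ times the entropy of the block of $P_1$ at long scale $2^x$, given $C_*,\Theta,P_2,P_3$ and the coarser digits of $P_1$.
\item For $y\in u_0+[z_0,z_0+\rho)$, define $\mathsf q(y)$ in the same way, with $P_1$ and $P_2$ exchanged.
\end{itemize}
As $z_0$ varies, this defines functions $\mathsf m\le1$ and $\mathsf q\le d$ attached to the \emph{strip} $(\rho,u_0)$. The strip \emph{serves} the lines $u$ with $|u-u_0|\le2\rho$.

Round the informations of all these blocks to multiples of $\delta\ell_0/10$, truncating at $(d+1)\ell_0$, and condition on the most likely outcome. Its probability is $2^{-O(N/\ell_0)}$, with a constant depending only on $\delta$ and earlier parameters. Call the resulting law $\pi_0$. From now on $\mathsf m$, $\mathsf q$ and the defects refer to $\pi_0$.

By (E2), most blocks are \emph{steady}, meaning that with high probability the information is at least its mean minus $\delta\ell_0$. Redefine $\mathsf m,\mathsf q$ to be zero on the other blocks, and then average them over grid intervals of length $\ell$.

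Also by (E2), spreading persists at most scales. Delete from all the $Z_l$ the intervals of length $\ell$ in which it fails too often, and then delete the points of $Z_l$ within $c\ell$ of its complement. The sets $Z_l$ are nested, each has $\Er/\ell$ components, and Proposition~\ref{wave}(b) holds for them. Every interval of length $\ell$ near $Z_l$ has $(l,K)$-spreading, with high probability, at most of its scales. Put $k(z)=\sum_l1_{Z_l}(z)$.

A line is \emph{exceptional} if it is served by a strip $(\rho,u_0)$ whose tiles have total defect greater than $\sqrt{\rho N}$. By Lemma~\ref{defect}, the set $\Exc$ of such lines has measure
\begin{equation}\label{exc}
|\Exc|\lesssim\sum_{\rho\in\mathcal R}\sqrt{\rho N}\lesssim\eta N.
\end{equation}

Let $S_u$ be the set of $x$ such that $\mathsf m(x)>3\delta$ for some strip serving a line $u'\le u$. It increases with $u$. A point $(x,z)$ on the line $u$ is a \emph{witness} if $k(z)\ge1$ and either
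\[ x\in S_u,\qquad\text{or}\qquad\mathsf q(x-z)>d-k(z)+3\delta\ \text{ for some strip serving }u. \]

\subsection{The saturation lemma}
For the variables of $C=C(x,z)$ at depth $h$, under $\pi_0$, put
\[ \mathsf a(x,z)=h^{-1}H(P_2\mid C,\Theta),\qquad\mathsf b(x,z)=h^{-1}H(P_3\mid C,\Theta). \]

\begin{lemma}\label{sat}
(i) Let $x\in S_{x-2z}$ and $z\in Z_l$. All but $\delta\ell$ of the integers within $2\ell$ of $x-z$ are widths of points $(x',z')$ within $20\ell$ of $(x,z)$ with $\mathsf a(x',z')\ge l-\delta$.

(ii) Let $(x,z)$ be a witness. All but $\delta\ell$ of the integer lines within $2\ell$ of $x-2z$ contain a point $(x',z')$ within $20\ell$ of $(x,z)$ with $\mathsf b(x',z')\ge1-\delta$.
\end{lemma}

\begin{proof}
Suppose first that $x\in S_{x-2z}$. Call a steady block \emph{active} if its original value of $\mathsf m$ is at least $2\delta$. Active blocks have density at least $\delta$ in the $\ell$-interval containing $x$. So a proportion $\gtrsim\delta^2/\ell_0$ of the integers $x'$ in that interval lie at the top of an active block and have active blocks of density $\gtrsim\delta$ in $[x'-\delta^2h,x']$.

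By Lemma~\ref{defect}, the mean of $D_h$ near $(x,z)$ is $O(h^2/\ell+1)$. Hence one such $x'$ can be fixed so that, for most $z'$ within $10\ell$ of $z$, the defect $D=D_h(x',z')$ is an arbitrarily small multiple of $h$, and spreading holds at most scales of $[z',z'+h]$. Fix such a $z'$, and condition everything on $C=C(x',z')$. The conditioning in the definition of $\mathsf m$ is finer than that used below. So by (E1), each active block of $P_1$ has information at least $0.9\delta\ell_0$ with high probability, given $\Theta$, $P_2$ and the coarser digits.

(i) Let $Q'$ be a conditionally independent copy of $Q$ given $(\Theta,P_2)$, and put $b=Q_1'-Q_1$. The top block is active, so $|b|\ge2^{-\ell_0}$ with high probability. Moreover,
\[ Q_2'=Q_2+b\Theta+O(2^{-h}),\qquad I(Q_1';Q,\Theta)\le I(P_1;\Theta,P_2)\le D. \]
Since $Q'$ has the law of $Q$, it follows that
\[ I(Q_2;\Theta\mid Q_1,Q_1')\le2D,\qquad H(Q_2'\mid Q_1,Q_1')\le H(Q_2\mid Q_1,Q_1')+D. \]
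By (E2), most components of $\Theta$ remain spread given $(Q_1,Q_1')$. Apply Lemma~\ref{inverse} to $Q_2/b$ and $\Theta$, given $(Q_1,Q_1')$, and sum over levels. This gives $H(Q_2\mid Q_1)\ge(l-\delta/2)h$. Finally $H(P_2\mid\Theta)\ge H(Q_2\mid Q_1)-D-O(1)$. As $z'$ varies, the widths $x'-z'$ cover the required set.

(ii) Let $l=k(z)$. If $x\in S_{x-2z}$, keep the choices above and put $W=P_2$. Otherwise $\mathsf q(x-z)>d-l+3\delta$. In that case make the same choices for the medium digits, fixing the width $x'-z'$ instead of $x'$, and put $W=P_1$. The active blocks of $P_2$ then have information at least $(d-l+0.9\delta)\ell_0$ with high probability.

Fix $0\le j\le h$. Let $\Theta_1,\dots,\Theta_r$ be conditionally independent copies of $\Theta$ given $Q$ and $\langle\Theta\rangle_j$, where $r$ is large in terms of $K$ and $\delta$. Put $v_a=\Theta_a-\Theta$ and $\Xi=(\Theta,\Theta_1,\dots,\Theta_r)$. For most $j$, with high probability, some $l$ of the vectors $2^jv_a$ span a parallelepiped of volume at least $K^{-O(1)}$.

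The short coordinate of $Q^{\Theta_a}$ is $P_3+V_a+O(2^{-h})$, where
\[ V_a=-v_a\cdot P_2+\tfrac12|v_a|^2P_1. \]
The pair $(Q,\Theta_a)$ has the law of $(Q,\Theta)$, and $I(Q;\Xi)\le(r+1)D$. So, with entropies taken at scale $2^{-h}$,
\[ H(P_3+V_a\mid\Xi)\le H(P_3\mid\Theta)+O(1)\le H(P_3\mid\Xi,P_1,P_2)+O(rD+1). \]
Thus both hypotheses of Lemma~\ref{inverse} hold for $P_3$ and $V_a$, given $(\Xi,W)$.

By (E2), most active blocks keep their information given $(\Xi,W)$. Consider one that starts at depth $i\le\delta^2h$. Put $i'=i+2j$ in the first case and $i'=i+j$ in the second. With high probability some $V_a$ has information $\gtrsim\delta\ell_0$ between the levels $i'$ and $i'+\ell_0+O(\log K)$. In the first case this is because $V_a$ is an affine function of $P_1$ with slope $|v_a|^2/2$. In the second it is because $l$ transverse projections determine a block of $P_2$ up to $2^{(d-l)\ell_0}K^{O(1)}$ possibilities. So with high probability, some $V_a$ has a $(1,2^{2\ell_0})$-spread component at level $i'$.

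Apply Lemma~\ref{inverse} with $M$ large and $\tau$ very small in terms of $\delta$, $r$ and $\ell_0$. Removing conditioning only increases entropy, so the quantity
\[ e(i')=1-M^{-1}H(\langle P_3\rangle_{i'+M}\mid\langle P_3\rangle_{i'},\Theta) \]
is much smaller than $\delta$ on average over active $i$ and over $j$ with $i'\le h$. For each $i$, the levels $i'$ cover $[\delta^2h,h]$ up to parity, and $e$ changes by $O(1/M)$ between adjacent levels. Summing gives $\mathsf b(x',z')\ge1-\delta/2$. As $z'$ varies, the lines $x'-2z'$ cover the required set up to parity. Changing $x'$ by 1 changes $\mathsf b$ by $O(1/h)$, which completes the proof.
\end{proof}

\section{Enlarging planks}

For a law $\pi$ of a pair $(p,\theta)$ with $p\in X$, put
\[ \m_\pi(x,y,u)=H_\pi(p\mid[x,y,u]). \]
This is increasing and Lipschitz, with constant 1 in $x$. To \emph{resample} in a cell $C=[x',y',u']_z$ is to draw a new point from the law of $p$ given $C$, independently of $\theta$. This does not change the law of $(p,\theta_z)$. If $\pi'$ is the new law and $x\ge x'$, $y\ge y'$, $u\ge u'$, then
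\begin{equation}\label{resample}
\m_{\pi'}(x,y,u)=H_\pi(C\mid[x,y,u])+H_\pi(p\mid C)+O(1).
\end{equation}

Call $\pi$ \emph{$(y,u)$-close} if, for each $z$, it can be coupled with $\pi_0$ so that the values of $\theta_{z+h}$ agree, and the two points differ by at most
\[ (2^{y_z+z},\,2^{y_z},\,2^u),\qquad y_z=\min\{y,u+z\}, \]
in the coordinates $p^{\theta_{z+h}}$. Entropies of cells containing this box are then the same for $\pi$ and $\pi_0$, up to $O(1)$. The property is needed only for $z$ up to the largest angular scale still in use.

\begin{lemma}\label{onestep}
Let $\pi$ be $(y,u)$-close and let $x'\le x$.
\begin{enumerate}
\item[(i)] If $x'-z'=y+h$ and $x'-2z'\le u$, put $(y',u')=(y+h,u)$ and $g=\mathsf a(x',z')$.
\item[(ii)] If $x'-2z'=u+h$ and $x'-z'\le y$, put $(y',u')=(y,u+h)$ and $g=\mathsf b(x',z')$.
\end{enumerate}
In either case there is a $(y'+O(1),u'+O(1))$-close law $\pi'$ with
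\[ \m_{\pi'}(x,y',u')\ge\m_\pi(x,y,u)+gh-O(1). \]
\end{lemma}
\begin{proof}
Let $C=[x',x'-z',u']_{z'+h}$. Let $C^-$ be its refinement by $h$ medium digits in case (i), and by $h$ short digits in case (ii). By closeness and monotonicity of entropy, $H_\pi(C^-\mid C)\ge gh-O(1)$. Since $C$ and $[x,y,u]$ determine $C^-$ up to $O(1)$ possibilities,
\[ \m_\pi(x,y,u)\le H_\pi(C\mid[x,y',u'])+H_\pi(p\mid C^-)+O(1). \]
Resample in $C$ and compare with \eqref{resample}. For $z\le z'$, the law of $(p,\theta_{z+h})$ is unchanged. For $z>z'$, the point has moved within $C$, whose sides are at most those in the definition of $(y',u')$-closeness. Gluing the couplings proves closeness.
\end{proof}

Repeated use of this lemma makes the parameters of closeness exceed their nominal values by $O(N/h)$. The scales lost in this way are skipped. This costs only $\Er$, and will not be mentioned again. Similarly, $x$ may be exceeded by $O(\ell)$.

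\begin{lemma}\label{path}
Fix $x$, and consider a path from $(y_1,u_1)$ to $(y_2,u_2)$ along which both coordinates are nondecreasing. Let $\mathcal O$ be the set of $u$ such that, when the path reaches $(y,u)$, the line $u$ has a witness $(x',z)$ with $x'\le x$ and width at most $y-c\ell$. Let $\mathsf n(y)$ be the largest value of $k(z)$, when the path reaches $(y,u)$, over all $z$ with
\[ y+z\le x,\qquad y-z\le u-c\ell,\qquad y+z\in S_{y-z}, \]
and let it be zero if there is no such $z$. If $\pi$ is $(y_1,u_1)$-close, there is a $(y_2,u_2)$-close law $\pi'$ with
\[ \m_{\pi'}(x,y_2,u_2)\ge\m_\pi(x,y_1,u_1)+|\mathcal O|+\int\mathsf n-\Er. \]
If $u$ is constant on the path and $2y_2-u\le x$, then $\mathsf n$ can be replaced by $\max\{\mathsf n,\mathsf q\}$ for any strip serving $u$. In that case the law of $(p,\theta_{y_1-u})$ is unchanged.
\end{lemma}
\begin{proof}
Follow the path in steps of length $h$, taking the steps in $y$ and in $u$ in the order in which the path reaches them. In each $\ell$-interval of lines, use the first witness encountered for the rest of the interval. In each $\ell$-interval of widths, do the same with the first $z$ attaining each value of $\mathsf n$. Lemma~\ref{sat} supplies a point for Lemma~\ref{onestep} at all but a proportion $O(\delta)$ of these scales, and the others are skipped. The margins $c\ell$ ensure the hypotheses of Lemma~\ref{onestep}.

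On a path with constant $u$, the points of the line $u-c\ell$ may be used instead on any $\ell$-interval. At these points $\mathsf a\ge\mathsf q-\delta$ on average, because $\mathsf q$ was defined with finer conditioning. All the points used have $z'\ge y_1-u$.
\end{proof}

Write $\m_\pi(u;z)=\m_\pi(u+2z,u+z,u)$.

\begin{lemma}\label{descent}
Let $u\notin\Exc$, let $z'<z''$, and let $\pi$ be $(u+z'',u)$-close. For any strip $(\rho,u_0)$ serving $u$,
\[ \m_\pi(u;z'')-\m_\pi(u;z')\le\int_{z'}^{z''}\big(2\mathsf m(u+2z)+\mathsf q(u+z)\big)\,dz+O(\sqrt{\rho N})+\Er. \]
\end{lemma}
\begin{proof}
At a cost of $O(\rho)$, move to the line $u_0+6\rho$ and descend through $z\in\rho\mathbb Z$. The drop from $z+\rho$ to $z$ is at most $O(1)$ plus the entropy of $2\rho$ long digits and $\rho$ medium digits, given the larger cell and $\theta_{z+\rho}$. By closeness, this entropy can be computed under $\pi_0$. Each of the two groups of digits is the range of one tile. Adding the conditioning that defines $\mathsf m$ or $\mathsf q$ lowers its entropy by at most a constant times the defect of that tile, plus $O(1)$. Now sum, using $u\notin\Exc$.
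\end{proof}

\section{Proof of Theorem~\ref{main}}\label{final}

\subsection{States}
Define the \emph{value}
\[ \Psi(\pi,u,z)=\m_\pi(u;z)+G([0,z])-(d+2\sigma)z-\alpha u. \]
The measures $G_l$ are those of Proposition~\ref{wave} at the start. After the first step they are replaced by Lebesgue measure on $Z_l$, which lowers no value by more than $\Er$.

A \emph{state} is a triple $(\pi,\bar u,\bar z)$, with $\pi$ being $(\bar u+\bar z,\bar u)$-close, which has the following two properties. Put $\bar x=\bar u+2\bar z$ and $S=\{s\ge0:\bar x-s\in S_{\bar u}\}$.
\begin{enumerate}
\item[(S1)] $|S\cap[0,s]|\ge(\sigma-\eta)s$ for $0\le s\le2\bar z$.
\item[(S2)] $G_l(J)\le|Z_l\cap J|+\Er$ for intervals $J$, and $G_l([z,\bar z])\le(1-\sigma)(\bar z-z)+\Er$.
\end{enumerate}
To obtain (S1) it is enough to know that $|S\cap[0,s]|\ge\sigma s-\Er$. Indeed, the point where $|S\cap[0,s]|-(\sigma-\eta)s$ is least is of size $\Er$, and $\bar x$ can be lowered by this amount.

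Take $\pi=\pi_0$ and $\bar u=1000\rho_*$. For the strip $(\rho_*,\bar u)$, the conditioning that defines $\mathsf m$ is coarser than that in Proposition~\ref{wave}(c). Also $\mathsf m\le1_{S_{\bar u}}+3\delta$. So that proposition gives an initial state with
\begin{equation}\label{initial}
\Psi\ge\log A-\sigma N-\Er.
\end{equation}

Say that the line $u$ is \emph{blocked below $z_0$} if either $z_0\le0$, or $u\notin\Exc$ and the line has no witness with $0\le z<z_0-c\ell$. In the second case, for such $z$ and every strip serving $u$,
\begin{equation}\label{blocked}
\mathsf q(u+z)+k(z)\le d+3\delta,\qquad u+2z\notin S_u\ \text{ if }z\in Z_1.
\end{equation}

\begin{lemma}\label{restart}
Suppose that $u$ is blocked below $z_0>0$, and that $\pi$ is $(u+z_0,u)$-close. Then there is a state $(\pi,u,\bar z)$ with $\bar z\le z_0$ and value at least $\Psi(\pi,u,z_0)-\Er$. For each strip $(\rho,u_0)$ serving $u$ and each $z'\in[0,\bar z]$, it satisfies
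\begin{equation}\label{flux}
\int_{z'}^{\bar z}\big(2\mathsf m(u+2z)+\mathsf q(u+z)+k(z)-d\big)\,dz\ge2\sigma(\bar z-z')-O(\sqrt{\rho N})-\Er.
\end{equation}
\end{lemma}
\begin{proof}
Choose $\bar z\in[0,z_0]$ to maximise $\Psi(\pi,u,\cdot)$. Lemma~\ref{descent} gives \eqref{flux}. With $\rho=\rho_*$, \eqref{flux} and the first part of \eqref{blocked} give $|S\cap[0,s]|\ge\sigma s-\Er$. The second part of \eqref{blocked} then gives (S2). Lower $\bar z$ by $\Er$ to obtain (S1).
\end{proof}

Starting from a state, apply Lemma~\ref{path} with $x=\bar x$ along a path that ends at width $\bar x-t$ on the line $u$. Put
\[ z_0=\bar x-t-u,\qquad s_0=t-z_0,\qquad v=u-\bar u=2(\bar z-t)+s_0, \]
and suppose that $s_0\ge0$. Shortening the plank from $\bar x$ to $\bar x-s_0=u+2z_0$ lowers $\m_{\pi'}$ by $s_0-\mathfrak d$, for some $\mathfrak d\ge0$. A direct computation shows that the value increases by at least
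\begin{equation}\label{increment}
\int\mathsf n+\mathfrak d-(v-|\mathcal O|)-G([z_0,\bar z])-\nu(\bar z-t)+\omega s_0-\Er.
\end{equation}
A \emph{step of size $v$} is such a move for which $u$ is blocked below $z_0$. It lowers $\bar z$ by at least $v/2$. Its \emph{loss} is the decrease in value, less $|\Exc\cap[\bar u,u]|$.

\subsection{The main step}

\begin{proposition}\label{step}
From any state, and for any $0\le v_0\le\bar z$, there is a step of size $v\ge v_0$ with loss at most $v_0+O(\eta v)+\Er$.
\end{proposition}

\begin{proof}
Let $t$ decrease from $\bar z$, and put $y=\bar x-t$. Let $u(t)$ be the least $u\ge\bar u+v_0$ that is blocked below $y-u$, and put $z_0(t)=y-u(t)$. Taking the sets of witnesses and exceptional lines to be open, this minimum exists and is right continuous in $t$. It is nondecreasing as $t$ decreases.

Consider the \emph{window} $W(t)=(z_0(t)+c\ell,t)$. Let $t_e$ be the largest $t\le\bar z$ whose window misses $Z_\kappa$; an empty window qualifies. Let $t_1$ be the first point of $Z_\kappa$ in $[t_e,\bar z]$, or $\bar z$ if there is none. Follow the path $(y,u(t))$ from $(\bar u+\bar z,\bar u)$ until $t=t_1$. Every line passed belongs to $\mathcal O$, except for exceptional lines and the first $v_0$.

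Put $z_0=z_0(t_1)$, $b=z_0(t_e)$ and $w=b-z_0$. The interval $(b+c\ell,t_1)$ misses $Z_\kappa$. If $t_1>t_e$, then $W(t_1)$ meets $Z_\kappa$, so $w>0$. By monotonicity of $u(t)$,
\begin{equation}\label{w}
0\le w\le t_1-t_e\le t_1-b.
\end{equation}
If $t_e<\bar z$, then right continuity shows that $[b,t_e]$ meets $Z_\kappa$.

\emph{The gain in width.} Let $Y_l$ be the set of $t\in[t_e,\bar z]$ such that $t-z\in S$ for some $z\in Z_l$ with $z_0(t)+c\ell<z\le t$. Then $\mathsf n(\bar x-t)\ge\sum_l1_{Y_l}(t)$. Since $0\in S$, the set $Y_l$ contains $Z_l\cap(t_e,\bar z]$.

Let $l\le\kappa$, and let $t>t_e$ lie outside $Y_l$. The window of $t$ meets $Z_l$. Condition \eqref{bent} holds with $e=c\ell$: for $z'$ in the window by the definition of $Y_l$, and for $z'<z_0(t)-c\ell$ by \eqref{blocked}. Suppose that $z\le t'$ and $t'\in[t_e,\bar z]$, and that either $[z,t']$ meets $Z_l$ or $t'=\bar z$. Apply Lemma~\ref{mann} to $T=(t',\bar z]\setminus Y_l$, using (S1), and use (S2) beyond $\sup T$. Since $Z_l$ has $\Er/\ell$ components, this gives
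\begin{equation}\label{Y}
|Y_l\cap[t',\bar z]|\ge G_l([z,\bar z])+\sigma(\bar z-t')-(1-\sigma)(t'-z)-\eta(\bar z-z)-\Er.
\end{equation}
Put $J=[t_e,t_e+w]$. Use \eqref{Y} with $z=t'=t_1$ for $l=\kappa$, and with $z=b$, $t'=t_e$ for $l<\kappa$. For $l>\kappa$ use $Y_l\supseteq Z_l$. Up to errors $O(\eta v)+\Er$, the result is
\begin{equation}\label{width}
\int\mathsf n+\sum_{l<\kappa}|Y_l\cap J|\ge G([b,\bar z])+\kappa\sigma(\bar z-t_1)+(\kappa-1)\big(w-(1-\sigma)(t_1-b)\big).
\end{equation}

\emph{The saving in length.} It is claimed that
\begin{equation}\label{saving}
\mathfrak d\ge\int_{z_0}^bk+\sum_{l<\kappa}|Y_l\cap J|-(d-2)w-\Er.
\end{equation}
Assume $w>0$. The line $u_e=u(t_e)$ is blocked below $b$. Consider its two points with $z=z_0$ and $z=b$. Denote their lengths by $x_L$ and $x_H=x_L+2w$, and their widths by $y_L$ and $y_H$. These widths correspond to the ends of $J$. By \eqref{w}, $y_L\ge\bar x-t_1$ and $x_L\ge\bar x-s_0$.

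The difference $\m(\bar x,y,u)-\m(x,y,u)$ is the conditional entropy of the long digits between $x$ and $\bar x$. It is at most $\bar x-x$, and it increases with $y$ and $u$. Let $\pi_L$ be obtained from the law at the end of the path by resampling in $C_L=C(x_L,z_0)$. By \eqref{resample}, this does not affect the difference for $x=x_L$, and it makes $\m_{\pi_L}(u_e;z_0)=H(p\mid C_L)+O(1)$. Hence
\[ \mathfrak d\ge\bar x-x_L-\m_{\pi_L}(\bar x,y_L,u_e)+H(p\mid C_L)-O(1). \]

Now apply the last part of Lemma~\ref{path} from $y_L$ to $y_H$ on the line $u_e$, with a strip of scale $\rho_*$. Put $\widetilde{\mathsf n}=\sum_{l<\kappa}1_{Y_l}$. This gives a law $\pi_H$, with the same value of $H(p\mid C_L)$, such that
\[ \m_{\pi_H}(\bar x,y_H,u_e)\ge\m_{\pi_L}(\bar x,y_L,u_e)+\int_J\max\{\widetilde{\mathsf n},\mathsf q\}-\Er. \]
Here $t\in J$ is identified with the point of the line $u_e$ of width $\bar x-t$. On the other hand, Lemma~\ref{descent} gives
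\[ \m_{\pi_H}(\bar x,y_H,u_e)\le\bar x-x_H+H(p\mid C_L)+\int_J(2\mathsf m+\mathsf q)+\Er. \]
Combining the last three inequalities,
\[ \mathfrak d\ge\int_J\big(2-2\mathsf m+(\widetilde{\mathsf n}-\mathsf q)_+\big)-\Er. \]
Where $k\ge1$, \eqref{blocked} shows that the integrand is at least $k+\widetilde{\mathsf n}-(d-2)-O(\delta)$. Where $k=0$ the same is true, because $\widetilde{\mathsf n}\le\kappa-1\le d-2$. This proves \eqref{saving}. The laws $\pi_L$ and $\pi_H$ are not used again.

\emph{Conclusion.} Substitute \eqref{width} and \eqref{saving} into \eqref{increment}, with $s_0=t_1-b+w$. Apart from the permitted losses, the value increases by at least
\[ (\kappa\sigma-\nu)(\bar z-t_1)+\big(\omega-(\kappa-1)(1-\sigma)\big)(t_1-b)+(\omega+\kappa+1-d)w. \]
By \eqref{num} and \eqref{w}, this is at least
\[ \big(2\omega+2-d+(\kappa-1)\sigma\big)w=\big((\kappa+1)\sigma-\nu\big)w\ge0.\qedhere \]
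\end{proof}

\subsection{Steps of definite size}
With $v_0=0$, Proposition~\ref{step} may make no progress, since blocked lines can accumulate at $\bar u$. This is dealt with at scales where the sets $Z_l$ have nearly constant density.

Let $\zeta_l(z)$ and $\zeta_l^*(z)$ be the densities of $Z_l$ in the grid intervals of lengths $\lambda_0$ and $\lambda_*$ containing $z$. By orthogonality of martingale differences, some $\lambda_0$ in the list of Section~\ref{par} satisfies $\sum_l\|\zeta_l^*-\zeta_l\|_2^2\le\eta^{12}N$. Fix it. Call $\bar z$ \emph{regular} if
\begin{equation}\label{regular}
\int_{\bar z-\lambda}^{\bar z}|\zeta_l^*(z)-\zeta_l(\bar z)|\,dz\le\eta^5\lambda\qquad\text{for all }l\text{ and all }\lambda\in[\lambda_*,\lambda_1].
\end{equation}
By the Hardy--Littlewood maximal inequality, the irregular points can be covered by $O(\eta N/\lambda_*)$ intervals of length $\lambda_*$.

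\begin{proposition}\label{regstep}
From a state given by Lemma~\ref{restart}, with $\bar z>\eta N$ regular, there is a step of size $v\ge\lambda_*$ with loss $O(\eta v)+\Er$.
\end{proposition}

\begin{proof}
Write $\zeta_l=\zeta_l(\bar z)$, and let $k_0$ be the number of $l$ with $\zeta_l\ge\eta$.

First, a consequence of Lemma~\ref{mann} is needed. Let $l\le k_0$, and let $U\subseteq[0,\lambda]$ be a finite union of intervals with $|U|\ge a\lambda$ and $a>\eta$. If $\eta^{-10}\lambda_*\le\lambda\lesssim\eta\lambda'$ and $\lambda'\le\lambda_1$, then
\begin{equation}\label{local}
Z_l+U\text{ has density at least }\min\{1,\zeta_l+a\}-O(\eta)\text{ in }[\bar z-\lambda',\bar z].
\end{equation}
To see this, let $s_1$ minimise $|U\cap[0,s]|-(a-\eta)s$ on $[0,\lambda]$. Then $U-s_1$ has density at least $a-\eta$ in $[0,s]$ for all $s\le\eta\lambda$. Cut $[\bar z-\lambda',\bar z]$ into intervals of length $\eta\lambda$. By \eqref{regular}, the mean of $|\zeta_l^*-\zeta_l|$ is at most $\eta^4$ on all but a proportion $O(\eta)$ of them. On each such interval, apply Lemma~\ref{mann} with $z_0=-\infty$, starting from the first point of $Z_l$. This proves \eqref{local}. Removing the points of $Z_l$ within $O(\lambda)$ of $\bar z$ does not affect the conclusion.

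Let $B$ be the set of $v\ge0$ such that $\bar u+v$ is blocked below $\bar z-v$. The other non-exceptional lines belong to $\mathcal O$ for any path from the state. Put
\[ b_i=\sup\{v^{-1}|B\cap[0,v]|:\eta\lambda_i\le v\le\lambda_i\}. \]
Choose $1\le i<I$ with $b_{i+1}\ge b_i-\eta$, and put $b=b_i$ and $\Lambda=\eta^3\lambda_i$. It is claimed that if $k_0\ge1$, then
\begin{equation}\label{dual}
\zeta_1+b\le1-\sigma+O(\eta),\qquad\frac{|S\cap[0,2\Lambda]|}{2\Lambda}\ge\sigma+\frac{k_0b}2-O(\eta).
\end{equation}

If $b\le3\eta$, this follows from (S1) and (S2). Otherwise choose $v'\in[\eta\lambda_{i+1},\lambda_{i+1}]$ such that $B'=B\cap[0,v']$ has density at least $b-\eta$. Remove from the $Z_l$ the points above $\bar z-2\lambda_{i+1}$. By \eqref{blocked}, $Z_1+B'/2$ is disjoint from $\bar z-S/2$. So \eqref{local} and (S1) give the first inequality.

For the second, take a strip of scale $\lambda_{i+1}$ serving $\bar u$ and all of $\bar u+B'$. By \eqref{blocked}, $\mathsf q(\bar u+z)\le d-l+3\delta$ for $z\in Z_l+B'$. By \eqref{local}, the mean of $d-\mathsf q(\bar u+z)$ over $[\bar z-\Lambda,\bar z]$ is then at least $\sum_{l\le k_0}(\zeta_l+b)-O(\eta)$. Substitute this into \eqref{flux}, whose error is $O(\eta^{10}\lambda_i)$. This proves \eqref{dual}.

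Now apply Proposition~\ref{step} with $v_0=\eta\lambda_i$. If the resulting size $v$ is at least $\lambda_i$, the proof is complete. Otherwise there are two cases.

\emph{Case $k_0<\kappa$.} Keep the width fixed, and stop at the line $u(\bar z)=\bar u+v_1$. Here $\eta\lambda_i\le v_1\le v$. By \eqref{increment}, the loss is at most
\[ \Big(b+\sum_l\zeta_l-\omega+O(\eta)\Big)v_1+\Er. \]
If $k_0=0$, use $b\le1\le\omega$. If $k_0\ge1$, then \eqref{dual} and \eqref{num} give, up to $O(\eta)$,
\[ b+\sum_l\zeta_l\le b+k_0(1-\sigma-b)\le(\kappa-1)(1-\sigma)\le\omega. \]

\emph{Case $k_0\ge\kappa$.} By \eqref{regular}, any subinterval of $[\bar z-v,\bar z]$ that misses $Z_\kappa$ has length $O(\eta v)$. So by \eqref{w}, the step just found has $s_0=O(\eta v)$. Go to the same endpoint along the different path
\[ u=\min\{\bar u+2(\bar z-t)+2\Lambda+2c\ell,\ u(t_1)\}. \]
Except on a set of length $O(\eta v)$, $\mathsf n(\bar x-t)\ge l$ whenever $t\in Z_l+(S\cap[0,2\Lambda])$. Since $k_0\ge2$, \eqref{local} and \eqref{dual} show that for each $l\le k_0$ this set has density at least $\zeta_l+\sigma+b-O(\eta)$ in $[t_1,\bar z]$. By \eqref{increment}, the loss is at most
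\[ \big(\nu+2b-k_0(\sigma+b)+O(\eta)\big)v/2+\Er. \]
This is $O(\eta v)+\Er$, because $\nu\le\kappa\sigma$ and $k_0\ge\kappa\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Start from the state in \eqref{initial}. While $\bar z>\eta N$, take a step and then apply Lemma~\ref{restart}. Use Proposition~\ref{step} with $v_0=\lambda_*$ for the first step and whenever $\bar z$ is irregular. Use Proposition~\ref{regstep} otherwise.

A step of size $v$ lowers $\bar z$ by at least $v/2\ge\lambda_*/2$. So the sizes sum to at most $N$, there are at most $N/\lambda_*$ steps, and $O(\eta N/\lambda_*)$ of them start at irregular points. The errors $\Er$ can be taken smaller than $\eta\lambda_*$. Together with \eqref{exc}, this shows that the value decreases by $O(\eta N)$ in total.

At the end $\bar z\le\eta N$, so the final cell lies in a ball of radius $2^{\bar u+O(\eta N)}$. The hypothesis on $X$ gives
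\[ \m_\pi(\bar u;\bar z)\le\log\gamma+\alpha\bar u+O(\eta N), \]
and hence the final value is at most $\log\gamma+O(\eta N)$. Comparing with \eqref{initial} proves \eqref{goal}. Since $\sigma>\sigma_n(\alpha)$ and $\eta>0$ were arbitrary, the theorem follows.
\end{proof}

\end{document}
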